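\documentclass[10pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\im}{\operatorname{Im}}

\title{\Large\textsc{Topological rigidity of strange non-chaotic attractors}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\small
We study the topological classification of strange non-chaotic attractors in the projective dynamics of analytic $\SL(2,\R)$-cocycles over a Diophantine circle rotation. The Lyapunov exponent of such an attractor turns out to be an invariant of topological conjugacy, and it is even preserved by factor maps. If the fibred rotation number is non-resonant, then every topological conjugacy is real-analytic and acts projectively on the fibres. Both statements fail for continuous attractors, and neither requires a large parameter.

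The proofs use the fact that, on small scales, the attractor is close to a rational function of bounded degree. As an application, Harper maps at spectral energies with different supercritical couplings are never conjugate. Finally, we show that the classical pinched skew products with strange attractors are pairwise non-conjugate as well.
\end{abstract}

\section{Introduction}

Attracting invariant graphs of quasiperiodically forced systems come in two kinds. They are either continuous curves or \emph{strange non-chaotic attractors} (SNA), that is, discontinuous graphs with a negative vertical Lyapunov exponent \cite{He,GOPY,Ke}. The classical invariants do not see the difference. In both cases the topological entropy vanishes, and the dynamics on the graph are measure-theoretically isomorphic to the forcing rotation.

Fuhrmann, Gr\"oger and J\"ager name the wish to separate the two kinds by a topological invariant as the origin of their work on amorphic complexity \cite{FGJ16}. For a family of pinched skew products with a large parameter, they show that this invariant is positive and finite after a null set has been discarded, whereas it vanishes for the corresponding continuous attractors. This leaves open how much of an SNA is visible to topological dynamics. It is natural to ask
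\begin{itemize}
\item[(i)] whether two SNA with the same rotation numbers can be told apart;
\item[(ii)] whether smooth quantities, such as the Lyapunov exponent, survive a topological conjugacy;
\item[(iii)] what a complete invariant looks like.
\end{itemize}

A good deal is known about individual attractors, including sensitive dependence \cite{GJK}, dimensions \cite{FGJ18} and the structure of minimal sets \cite{Ja,Bj07,BJo,BCJL,Bj15}. To our knowledge, however, the above questions have not been answered. Continuous attractors suggest that little survives: the constant matrices $\mathrm{diag}(e^L,e^{-L})$ with $L>0$ all induce conjugate projective maps, with conjugacies $x\mapsto\mathrm{sign}(x)|x|^\gamma$. We show that strange attractors behave in the opposite way.\medskip

Let $\T=\R/\Z$ and let $\PP$ be the real projective line. An \emph{analytic cocycle} $(\alpha,A)$ consists of an irrational $\alpha$ and a real-analytic map $A:\T\to\SL(2,\R)$. It acts on $\T\times\PP$ by
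\[
f_A(\theta,x)\ :=\ (\theta+\alpha,A(\theta)x)\ .
\]
We let $A_n(\theta):=A(\theta+(n-1)\alpha)\cdots A(\theta)$ and define the \emph{Lyapunov exponent}
\[
L(\alpha,A)\ :=\ \lim_{n\to\infty}\frac1n\int_\T\log\|A_n(\theta)\|\,d\theta\ .
\]
If it is positive, then the unstable and stable Oseledets directions $u,s:\T\to\PP$ are invariant graphs of $f_A$. The graph $u$ is attracting, with vertical exponent $-2L(\alpha,A)$. The cocycle is \emph{uniformly hyperbolic} if $\|A_n(\theta)\|$ grows exponentially, uniformly in $\theta$. It is \emph{non-uniformly hyperbolic} if the exponent is positive but the growth is not uniform. In the latter case $u$ is an SNA, and $f_A$ has a unique minimal set $M$, which carries both graphs \cite{He}.

We write $\|t\|$ for the distance from $t$ to $\Z$, and call $\alpha$ \emph{Diophantine} if there are $c,\tau>0$ with $\|k\alpha\|\geq c|k|^{-\tau}$ for all integers $k\neq0$.

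\begin{theorem}\label{t.exponent}
Let $(\alpha,A)$ and $(\alpha',A')$ be non-uniformly hyperbolic analytic cocycles, with $\alpha$ Diophantine. If there is a continuous map $\pi:M\to\T\times\PP$ with $\pi\circ f_A=f_{A'}\circ\pi$, then
\[
L(\alpha,A)\ =\ L(\alpha',A')\ .
\]
In particular, the Lyapunov exponent is an invariant of topological conjugacy, both of $f_A$ and of $f_A|_M$.
\end{theorem}

We prove this in Section~\ref{s.exponent}. In order to state the second result, identify $\PP$ with $\R/\Z$ by means of the angle, and let $F_\theta:\R\to\R$ be a lift of the action of $A(\theta)$ which depends continuously on $\theta\in\R$. Then $F_{\theta+1}=F_\theta+k_A$ for some integer $k_A$. If $k_A=0$, the \emph{fibred rotation number} $\rho$ is the integral of $F_\theta(x)-x$ with respect to any $f_A$-invariant probability measure \cite{He}. We call the cocycle \emph{resonant} if $k_A=0$ and $\rho\in\Z+\alpha\Z$, and \emph{non-resonant} otherwise.

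\begin{theorem}\label{t.rigidity}
Let $(\alpha,A)$ and $(\alpha',A')$ be non-uniformly hyperbolic analytic cocycles, with $\alpha$ Diophantine and $(\alpha,A)$ non-resonant. Then every continuous map $\pi:\T\times\PP\to\T\times\PP$ with $\pi\circ f_A=f_{A'}\circ\pi$ has the form
\[
\pi(\theta,x)\ =\ (k\theta+c,B(\theta)x)\ ,
\]
where $k\in\Z\setminus\{0\}$, $c\in\T$ and $B:\T\to\PGL(2,\R)$ is real-analytic. If $\pi$ is a homeomorphism, then $k=\pm1$.
\end{theorem}

Sections~\ref{s.nonresonant} and~\ref{s.analytic} contain the proof. Thus, the complete invariant asked for in (iii) is the analytic conjugacy class of the cocycle itself. In particular, the exponents of the complexified cocycles $A(\cdot+iy)$ for small $y$, and hence Avila's acceleration \cite{Av}, are topological invariants in this situation.

The main examples are the Schr\"odinger cocycles
\[
A(\theta)\ =\ \begin{pmatrix}E-V(\theta)&-1\\1&0\end{pmatrix}
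\]
with an analytic potential $V$. They are non-uniformly hyperbolic whenever the exponent is positive and $E$ lies in the spectrum of the associated operator \cite{Jo}. Up to sign and modulo one, $\rho$ is the integrated density of states $N(E)$ \cite{DS}. Hence, only countably many spectral energies are resonant. For $V(\theta)=2\lambda\cos2\pi\theta$, the map $f_A$ is the \emph{Harper map} $f_{\lambda,E}$, and for $\lambda>1$ the exponent equals $\log\lambda$ on the spectrum \cite{BJi}. We obtain

\begin{corollary}
Let $\alpha$ be Diophantine and $\lambda,\lambda'>1$, and let $E,E'$ lie in the respective spectra. If $f_{\lambda,E}$ and $f_{\lambda',E'}$ are topologically conjugate, then $\lambda=\lambda'$. If moreover $N(E)\notin\Z+\alpha\Z$, then the conjugacy is real-analytic.
\end{corollary}

Since $N$ takes every value in $[0,1]$ on the spectrum, each rotation number is shared by uncountably many pairwise non-conjugate SNA. The same phenomenon occurs in the non-linear family
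\begin{equation}\label{e.pinched}
g_a:\T\times[0,1]\to\T\times[0,1]\ ,\qquad g_a(\theta,x)\ =\ \big(\theta+\alpha,\tanh(ax)\,|\sin\pi\theta|\big)
\end{equation}
considered in \cite{FGJ16}, which has an SNA precisely if $a>2$ \cite{Ke}.

\begin{proposition}\label{p.pinched}
If $\alpha$ is Diophantine, then the maps $g_a$ with $a>2$ are pairwise non-conjugate.
\end{proposition}

The short argument in Section~\ref{s.pinched} shows the source of rigidity in its simplest form. A conjugacy is an isometry in the base, so that it has to respect the widths of the peaks of the attractor. For cocycles, it has to respect their shapes as well. These are given by rational functions, which forces the conjugacy to be algebraic on certain arcs in the fibres. The dynamics then spread and improve this property.

Several ingredients have well-known predecessors. Large deviation estimates for analytic cocycles go back to \cite{BG,GS01}, and our proof of the version we need is modelled on the potential-theoretic argument in \cite{AJS}. Local descriptions of transfer matrices by polynomials of controlled degree appear in \cite{GS08}. Magnifying a conjugacy by the dynamics is a classical device in rigidity theory, see \cite{Mo,SS}. Section~\ref{s.analytic} relies on Avila's global theory \cite{Av}.

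We only treat a single Diophantine frequency. For resonant cocycles, our proof shows that $\pi$ is projective on an arc between $u(\theta)$ and $s(\theta)$ in almost every fibre, but we make no claim about analyticity in this case.

\section{Invariant graphs on small scales}\label{s.small}

From now on $\alpha$ is Diophantine. In this section, $(\alpha,A)$ is an analytic cocycle with exponent $L>0$. We fix $y_0,C_0>0$ such that $A$ is holomorphic and satisfies $\|A\|\leq e^{C_0}$ on a neighbourhood of $\{|\im z|\leq y_0\}$. We denote the metric on $\PP=\R/\Z$ by $d$, and a unit vector in the direction $x\in\PP$ by $\hat x$. Statements about $u$ can be turned into statements about $s$, and conversely, by passing to the inverse cocycle $(-\alpha,A(\cdot-\alpha)^{-1})$.

\subsection{Invariant measures}

Let $\mu^u$ and $\mu^s$ be the lifts of Lebesgue measure to the graphs of $u$ and $s$. The continuous function
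\[
\varphi(\theta,x)\ :=\ \log\|A(\theta)\hat x\|
\]
has integral $L$ with respect to $\mu^u$ and $-L$ with respect to $\mu^s$. The following facts are classical \cite{He}.

\begin{lemma}\label{l.measures}
The only ergodic measures of $f_A$ are $\mu^u$ and $\mu^s$, and every measurable invariant graph equals $u$ or $s$ almost everywhere. If the cocycle is non-uniformly hyperbolic, then every non-empty compact invariant set carries both measures. In particular, $M=\operatorname{supp}\mu^u=\operatorname{supp}\mu^s$ is the unique minimal set.
\end{lemma}

\begin{proof}
For almost every $\theta$, the forward orbit of each $(\theta,x)$ with $x\neq s(\theta)$ is asymptotic to that of $(\theta,u(\theta))$. Hence, an ergodic measure other than $\mu^s$ equals $\mu^u$. An invariant graph carries an ergodic measure, so that it is $u$ or $s$.

If a compact invariant set carries only one of the two measures, then the Birkhoff averages of $\varphi$ converge uniformly on it to $L$ or $-L$. This set meets every fibre and $\|A_n\|=\|A_n^{-1}\|$, so that $\|A_n\|$ grows uniformly.
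\end{proof}

\subsection{Large deviations}

\begin{lemma}\label{l.sum}
Let $0<r\leq1/8$. For all sufficiently large $R$ and all $t\in\T$, we have
\[
\frac1R\sum_{j=0}^{R-1}\log^+\frac{r}{\|t+j\alpha\|}\ \leq\ 9r+\frac1R\log^+\frac{r}{\min_{0\leq j<R}\|t+j\alpha\|}\ .
\]
\end{lemma}

\begin{proof}
Let $q\leq R<q'$ be consecutive denominators of the continued fraction of $\alpha$. Divide the indices into at most $2R/q$ blocks of at most $q$ consecutive integers. The points $t+j\alpha$ of one block are $1/(2q)$-separated. Apart from the one closest to $0$, they therefore contribute at most $\sum_{i\geq1}\log^+(4qr/i)\leq4qr$.

All $R$ points are $1/(2q')$-separated, so that each of them, except for the closest one overall, contributes at most $\log q'$. Hence, the claim holds with $8r+2q^{-1}\log q'$ in place of $9r$. Finally, $q^{-1}\log q'\to0$ since $\alpha$ is Diophantine.
\end{proof}

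\begin{lemma}\label{l.ldt}
For every $\eps>0$ there exists $c>0$ such that for all large $n$
\[
\Leb\big\{\theta\ \big|\ \|A_n(\theta)\|<e^{n(L-\eps)}\big\}\ \leq\ e^{-cn}\ .
\]
Moreover, $\|A_n(\theta)\|\leq e^{n(L+\eps)}$ for all $\theta$ and all large $n$.
\end{lemma}

\begin{proof}
The function $v_n:=n^{-1}\log\|A_n\|$ is subharmonic and satisfies $|v_n(z+\alpha)-v_n(z)|\leq2C_0/n$. Its mean over the line $\im z=y$ is convex and even in $y$, and hence at least $L$.

Let $\eps':=\eps/44$ and choose $p$ with $\int v_p\,d\theta<L+\eps'/3$. By continuity of $v_p$, subadditivity and unique ergodicity of the rotation by $p\alpha$, there is $r\in(0,1/8]$ such that $v_n\leq L+\eps'$ on $\{|\im z|\leq4r\}$ for all large $n$. This proves the second statement.

On this strip, $w:=L+\eps'-v_n$ is non-negative and superharmonic. Its horizontal means form a concave function with values in $[0,\eps']$. Consequently, the Riesz measure $\mu:=-\Delta w/2\pi$ has mass at most $\eps'/r$ on $\T\times[-r,r]$. For real $x$, Jensen's formula gives
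\begin{equation}\label{e.jensen}
w(x)\ \leq\ \frac1{\pi r^2}\int_{|z-x|<r}w\ +\ \int_{\T\times[-r,r]}\log^+\frac{r}{\|x-\operatorname{Re}\zeta\|}\,d\mu(\zeta)\ .
\end{equation}

Let $X$ be the set in the statement, which we may assume to have positive measure, and let $R:=\lfloor\eps n/(4C_0)\rfloor$. Then $w(\theta+j\alpha)\geq\eps/2$ for $\theta\in X$ and $0\leq j<R$. We average \eqref{e.jensen} over these points. For large $n$, no point lies in more than $3rR$ of the $R$ discs belonging to a given $\theta$. Hence, the first term averages to at most $2\eps'$.

For the second term we use Lemma~\ref{l.sum}. The function $\theta\mapsto\log^+(r/\min_j\|\theta+j\alpha-\operatorname{Re}\zeta\|)$ exceeds $t$ on a set of measure at most $2Re^{-t}$, so that its mean over $X$ is at most $1+\log(2R/\Leb(X))$. Altogether,
\[
\frac\eps2\ \leq\ 11\eps'+\frac{\eps'}{rR}\Big(1+\log\frac{2R}{\Leb(X)}\Big)\ .
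\]
This yields $\Leb(X)\leq2eR\,e^{-11rR}$.
\end{proof}

\begin{corollary}\label{c.ldt}
For every $\eps>0$ there exists $c>0$ such that for all large $n$
\[
\|A_n(\theta)\hat u(\theta)\|\ \geq\ e^{n(L-\eps)}\quad\text{and}\quad\|A_n(\theta)\hat s(\theta)\|\ \leq\ e^{-n(L-\eps)}
\]
for all $\theta$ outside a set $X_n$ of measure at most $e^{-cn}$.
\end{corollary}

\begin{proof}
We may assume $\eps<L$. Let $\eps':=\eps/4$ and let $s_m(\theta)$ be the most contracted direction of $A_m(\theta)$. Recall that $d(s_m,s_{m+1})\leq C\|A_m\|^{-2}$ and that $s_m\to s$ almost everywhere. Outside a set of exponentially small measure, we have $\|A_m\|\geq e^{m(L-\eps')}$ for all $m\geq n$. There, we obtain
\[
\|A_n\hat s\|\ \leq\ \|A_n\|^{-1}+C'\|A_n\|e^{-2n(L-\eps')}\ \leq\ e^{-n(L-\eps)}\ .
\]
The estimate for $u$ is the same statement for the inverse cocycle.
\end{proof}

\subsection{Rational approximation and limit sets}

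A \emph{rational map of degree at most $K$} is a map $R=[P_1:P_2]:\R\to\PP$ given by real polynomials of degree at most $K$, not both zero. After cancelling common factors, it is continuous. By normalising the coefficients, one sees that every sequence of such maps has a subsequence which converges to a rational map outside a finite set.

\begin{lemma}\label{l.rational}
For every $H\geq1$ there exists $K$ with the following property. If $r$ is sufficiently small and $I$ is an interval of length at most $r$, then there is a rational map $R$ of degree at most $K$ such that
\[
\Leb\{\theta\in I\mid d(u(\theta),R(\theta))>r\}\ \leq\ r^H\ .
\]
The same holds for $s$.
\end{lemma}

\begin{proof}
For each $\theta$, the set of directions $x$ with $\|A_n(\theta)\hat x\|<1$ has measure at most $\|A_n(\theta)\|^{-1}$. By Lemma~\ref{l.ldt} and Fubini's Theorem, there is $x=x_n$ such that $\|A_n(\theta)\hat x\|\geq1$ outside a set of exponentially small measure. As $\det A_n=1$, we have
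\[
d\big(A_n(\theta)x,u(\theta+n\alpha)\big)\ \leq\ \|A_n(\theta)\hat x\|^{-1}\|A_n(\theta)\hat u(\theta)\|^{-1}\ .
\]
Let $W(z):=A_n(z-n\alpha)\hat x$. By Corollary~\ref{c.ldt}, there is $c>0$ such that the direction of $W(\theta)$ is $e^{-cn}$-close to $u(\theta)$ outside a set of measure $e^{-cn}$.

Choose $n:=\lceil c^{-1}(H+1)\log(1/r)\rceil$. We have $e^{-C_0n}\leq\|W\|\leq e^{C_0n}$ on $\{|\im z|\leq y_0\}$. Hence, the Taylor polynomial of degree $K$ at a point of $I$ approximates $W$ on $I$ with relative error at most $2e^{2C_0n}(r/y_0)^{K+1}$. This is $O(r^2)$ if $K\geq2C_0(H+1)/c+1$, and we let $R$ be the direction of this polynomial.
\end{proof}

Now suppose that each coordinate of $\Phi:\T\to\PP^p$ is an Oseledets direction of some analytic cocycle over $\alpha$ with positive exponent. Let $H\geq1$ and let $I_j$ be intervals of length at most $r_j\to0$ which converge to a point $\theta_*$. We set
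\[
m_j(U)\ :=\ r_j^{-H}\,\Leb\{\theta\in I_j\mid\Phi(\theta)\in U\}\ .
\]
After passing to a subsequence, $m_j(U)$ converges in $[0,\infty]$ for all $U$ in a countable base of the topology. Let $Z$ be the set of points such that $m_j(U)\to\infty$ for all their neighbourhoods $U$. We call $Z$ a \emph{limit set of $\Phi$ of order $H$ at $\theta_*$}.

The set $Z$ is closed, and $m_j$ remains bounded on every compact set disjoint from $Z$. Further, $\{\theta_*\}\times Z$ is contained in the support of the lift of Lebesgue measure to the graph of $\Phi$.

By a \emph{$D$-form} we mean a non-zero real polynomial on $\R^2\times\R^2$ which is homogeneous of degree $D$ in each factor. Its zero set is regarded as a subset of $\PP\times\PP$.

\begin{proposition}\label{p.limit}
Every limit set $Z$ is connected. There is $D$, depending only on $\Phi$ and $H$, such that the projection of $Z$ to any two coordinates lies in the zero set of a $D$-form.
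\end{proposition}

\begin{proof}
Lemma~\ref{l.rational} provides maps $R_j:I_j\to\PP^p$, with rational coordinates of degree at most $K$, which are $r_j$-close to $\Phi$ outside a set of measure $pr_j^H$. Hence, every point of $Z$ is a limit of values of the $R_j$.

Let $D:=2K$. The condition that a form vanishes along two given coordinates of $R_j$ amounts to at most $2DK+1$ linear equations in $(D+1)^2$ unknowns, so that it is satisfied by some $D$-form. Any limit of these forms, after normalisation, vanishes on the corresponding projection of $Z$.

Assume for a contradiction that $Z$ is disconnected. Then there are disjoint sets $V_1,V_2$, each a finite union of closed boxes, whose interiors cover $Z$ and both meet $Z$. Let $E_j^i:=\{\theta\in I_j\mid R_j(\theta)\in V_i\}$. Then
\[
r_j^{-H}\Leb(E_j^i)\to\infty\quad\text{for }i=1,2\ ,\qquad\Leb\big(I_j\setminus(E_j^1\cup E_j^2)\big)=O(r_j^H)\ .
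\]
Due to the degree bound, $E_j^i$ is a union of boundedly many intervals. Thus, there are $\ell_j$ with $r_j^{-H}\ell_j\to\infty$ such that both $E^1_j$ and $E^2_j$ contain an interval of length $\ell_j$. Sliding one of these to the other, we find an interval of length $\ell_j$ of which exactly one half belongs to $E^1_j$.

Rescale this interval to $[0,1]$. Along a subsequence, the rescaled maps $R_j$ converge almost everywhere to a continuous map $[0,1]\to\PP^p$. The limit takes its values in $V_1\cup V_2$ and meets both sets, which is impossible.
\end{proof}

\section{Invariance of the Lyapunov exponent}\label{s.exponent}

\subsection{Reduction to a common base}

Let $\pi=(\pi_1,h)$ be as in Theorem~\ref{t.exponent}. Then $e^{2\pi i\pi_1}$ is an eigenfunction of $(f_A,\mu^u)$, and this system is isomorphic to the rotation by $\alpha$. Hence, $\pi_1(\theta,x)=k\theta+c$ holds $\mu^u$-almost everywhere, where $\alpha'=k\alpha\bmod1$ and thus $k\neq0$. By continuity, this holds on all of $M$.

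The cocycle $(\alpha,A'(k\,\cdot+c))$ is non-uniformly hyperbolic and has the same exponent as $(\alpha',A')$. We use it in place of the latter, and denote its exponent by $L'$ and its Oseledets directions by $u',s'$. Writing $M_\theta:=\{x\mid(\theta,x)\in M\}$ and $h_\theta:=h(\theta,\cdot)$, we then have a continuous map $h:M\to\PP$ with
\begin{equation}\label{e.equivariance}
h_{\theta+\alpha}(A(\theta)x)\ =\ A'(\theta)h_\theta(x)\qquad\text{for }x\in M_\theta\ .
\end{equation}

By Lemma~\ref{l.measures}, each of the graphs $\psi(\theta):=h_\theta(u(\theta))$ and $h_\theta(s(\theta))$ equals $u'$ or $s'$ almost everywhere. They are different. Indeed, the image of $M$ under $(\theta,x)\mapsto(\theta,h_\theta(x))$ carries both ergodic measures of $f_{A'}$, and these lift to invariant measures on $M$.

\subsection{Algebraic arcs}

The next lemma is the point where non-uniform hyperbolicity produces non-trivial limit sets.

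\begin{lemma}\label{l.peaks}
There exists $H$ such that for almost every $\theta$, the map $\Phi:=(u,s,\psi)$ has a limit set of order $H$ at $\theta$ which contains points of the form $(u(\theta),s(\theta),\,\cdot\,)$ and $(s(\theta),\,\cdot\,,\,\cdot\,)$.
\end{lemma}

\begin{proof}
Let $\eps:=L/10$ and take $c$ and $X_n$ from Corollary~\ref{c.ldt}. As the cocycle is not uniformly hyperbolic, there are arbitrarily large $n$ and points $\theta_n$ with $\|A_n(\theta_n)\|\leq e^{\eps n}$. We only consider such $n$.

Let $I$ and $I'$ be the intervals with centre $\theta_n$ of lengths $r:=e^{-cn/2}$ and $e^{-C_1n}$, where $C_1:=\max\{2C_0,c\}$. Cauchy's estimate gives $\|A_n\|\leq2e^{\eps n}$ on $I'$ for large $n$. Fix $H$, independent of $n$, with $r^{H-1}\leq e^{-2C_1n}$.

Partition $\PP^3$ into $n^3$ cubes of side length $1/n$. We call $\theta\in I$ \emph{fat} if for every $0\leq m<n$ the cube containing $\Phi(\theta+m\alpha)$ has a preimage of measure at least $r^{H-1}$ in $I+m\alpha$. The remaining points of $I$ have measure at most $n^4r^{H-1}$. Hence, we can choose fat points $\theta'\in I\setminus X_n$ and $\theta''\in I'$ along whose orbits the graphs are defined and invariant.

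Let $\nu$ be a weak limit, as $n\to\infty$, of the uniform distributions on the points
\begin{equation}\label{e.sample}
\big(\theta_n+m\alpha,\ u(\theta'+m\alpha),\ s(\theta'+m\alpha),\ u(\theta''+m\alpha)\big)\ ,\qquad0\leq m<n\ .
\end{equation}
Since $r\to0$, the measure $\nu$ is invariant under the diagonal action of the cocycle on $\T\times\PP^3$. By Lemma~\ref{l.measures}, each of the fibre coordinates $x_1,x_2,x_3$ is $\nu$-almost surely equal to $u(\theta)$ or $s(\theta)$. The choice of $\theta'$ and $\theta''$ implies
\[
\int\varphi(\theta,x_1)\,d\nu\geq L-\eps\ ,\qquad\int\varphi(\theta,x_2)\,d\nu\leq-L+\eps\ ,\qquad\int\varphi(\theta,x_3)\,d\nu\leq\eps\ .
\]
Therefore, the events $x_1=u(\theta)$, $x_2=s(\theta)$ and $x_3=s(\theta)$ have probabilities at least $0.95$, $0.95$ and $0.45$, respectively. Their intersection is invariant and has positive probability. The restriction of $\nu$ to it thus projects to a positive multiple of Lebesgue measure.

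Consequently, for almost every $\theta$ the point $(\theta,u(\theta),s(\theta),s(\theta))$ is a limit of points \eqref{e.sample}, with $n\to\infty$ and suitable $m=m(n)$. Pass to a subsequence along which $\Phi(\theta'+m\alpha)$ and $\Phi(\theta''+m\alpha)$ converge and the intervals $I+m\alpha$ define a limit set. Since $\theta'$ and $\theta''$ are fat, this set contains both limits.
\end{proof}

For distinct $a,b\in\PP$ and an orientation $\sigma\in\{+,-\}$, let $[a,b]_\sigma$ be the closed arc from $a$ to $b$ in the direction $\sigma$. We say $h_\theta$ is \emph{$D$-algebraic} on a set $J\subseteq\PP$ if $J\subseteq M_\theta$ and the graph of $h_\theta|_J$ lies in the zero set of a $D$-form. We call $\sigma$ \emph{admissible} if, for some $D$ and almost every $\theta$, the map $h_\theta$ is $D$-algebraic on $[u(\theta),s(\theta)]_\sigma$. Finally, let $\Lambda\subseteq\T\times\PP^2$ be the support of the lift of Lebesgue measure to the graph of $(u,s)$.

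\begin{corollary}\label{c.arcs}
\begin{itemize}
\item[(a)] There exists an admissible orientation.
\item[(b)] For almost every $\theta$, there are $(a,b)\neq(u(\theta),s(\theta))$ arbitrarily close to $(u(\theta),s(\theta))$ with $(\theta,a,b)\in\Lambda$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $Z$ be the limit set at $\theta$ provided by Lemma~\ref{l.peaks}. By continuity of $h$, its points have the form $(a,b,h_\theta(a))$ with $(\theta,a,b)\in\Lambda$. By Proposition~\ref{p.limit}, it is connected, and this gives (b). Further, its first projection contains one of the two arcs between $u(\theta)$ and $s(\theta)$, and $h_\theta$ is $D$-algebraic there.

For each $\sigma$, the set of $(\theta,a,b)$ such that $h_\theta$ is $D$-algebraic on $[a,b]_\sigma$ is closed in $\{a\neq b\}$. By \eqref{e.equivariance}, it is invariant. Hence, (a) follows from ergodicity.
\end{proof}

\subsection{Power maps}

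Given $\gamma>0$, we call a map from an arc $J$ to $\PP$ a \emph{$\gamma$-power map} if it has the form $x\mapsto N_2(N_1(x)^\gamma)$, where $N_1,N_2$ are projective maps and $N_1(J)=[0,\infty]$. Such a map has a finite non-zero derivative in the interior of $J$. If $\gamma\neq1$, then its one-sided derivatives at the endpoints are zero or infinite.

\begin{lemma}\label{l.power}
Let $\sigma$ be admissible and $\gamma:=L'/L$.
\begin{itemize}
\item[(a)] For almost every $\theta$, the map $h_\theta$ is a $\gamma$-power map on $[u(\theta),s(\theta)]_\sigma$.
\item[(b)] For all $(\theta,a,b)\in\Lambda$ with $a\neq b$, we have $[a,b]_\sigma\subseteq M_\theta$, and on this arc $h_\theta$ is either constant or a $\gamma$-power map.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Use the basis $\hat u(\theta),\hat s(\theta)$ to define a projective coordinate in which $u(\theta)=0$, $s(\theta)=\infty$ and the arc is $[0,\infty]$. In the target, use a corresponding coordinate with $u'(\theta)=0$ and $s'(\theta)=\infty$. The two cocycles then act by multiplication with measurable functions $\lambda>0$ and $\lambda'$, where $\log\lambda$ and $\log|\lambda'|$ are bounded and have means $-2L$ and $-2L'$. The map $h_\theta$ becomes a continuous function $G_\theta:[0,\infty]\to\R\cup\{\infty\}$ with
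\begin{equation}\label{e.G}
G_{\theta+\alpha}(\lambda(\theta)x)\ =\ \lambda'(\theta)\,G_\theta(x)\qquad\text{and}\qquad\{G_\theta(0),G_\theta(\infty)\}=\{0,\infty\}\ .
\end{equation}
Note that $\lambda_n(\theta):=\prod_{j=0}^{n-1}\lambda(\theta+j\alpha)\to0$ almost everywhere.

Near $x=0$, the function $G_\theta$ follows a branch of an algebraic curve. By Puiseux's Theorem, either it is identically $0$ or $\infty$ near $0$, or
\[
G_\theta(x)\ =\ c(\theta)\,x^{\beta(\theta)}(1+o(1))\qquad\text{as }x\to0\ ,
\]
with $c(\theta)\neq0$. By \eqref{e.G} and ergodicity, the same alternative holds for almost all $\theta$.

In the first case, there are $\eta>0$ and a set of positive measure on which $G_\theta$ is constant on $[0,\eta]$. Almost every orbit visits this set infinitely often, and $\lambda_n\to0$. By \eqref{e.G}, the function $G_\theta$ is then constant on $[0,\infty)$, which contradicts $G_\theta(0)\neq G_\theta(\infty)$.

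In the second case, $\beta$ is invariant and hence almost surely constant, and we have $c(\theta+\alpha)\lambda(\theta)^\beta=\lambda'(\theta)c(\theta)$. A bounded function which is a measurable coboundary has mean zero, so that $\beta=L'/L=\gamma$. The functions $\tilde G_\theta(x):=G_\theta(x)/(c(\theta)x^\gamma)$ satisfy
\[
\tilde G_\theta(x)\ =\ \tilde G_{\theta+n\alpha}(\lambda_n(\theta)x)\qquad\text{and}\qquad\lim_{x\to0}\tilde G_\theta(x)=1\ .
\]
By Egorov's Theorem, the latter convergence is uniform on a set of positive measure. Using returns to this set as before, we obtain $\tilde G_\theta\equiv1$.

(b) There are $\theta_j\to\theta$ satisfying (a) with $(u(\theta_j),s(\theta_j))\to(a,b)$. The corresponding arcs converge to $[a,b]_\sigma$, which thus lies in $M_\theta$. Write $h_{\theta_j}=N_2^j((N_1^j)^\gamma)$ on these arcs. Since $a\neq b$ and scalings can be absorbed in $N_2^j$, we may assume that $N^j_1$ converges to a projective map. By uniform continuity of $h$, the maps $N_2^j$ then converge uniformly on $[0,\infty]$. A uniform limit of projective maps on an arc is projective or constant.
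\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{t.exponent}]
Let $\sigma$ be admissible and choose $\theta$ such that Corollary~\ref{c.arcs}(b) and Lemma~\ref{l.power}(a) apply. Take $(\theta,a,b)\in\Lambda$ with $(a,b)$ close to, but different from, $(u(\theta),s(\theta))$.

The arcs $[a,b]_\sigma$ and $[u(\theta),s(\theta)]_\sigma$ overlap, so that $h_\theta$ is not constant on the first one. By Lemma~\ref{l.power}, it is a $\gamma$-power map on both. As the arcs are different, an endpoint of one lies in the interior of the other. Comparing the derivatives at this point gives $\gamma=1$, that is, $L=L'$.
\end{proof}

\section{Non-resonant cocycles}\label{s.nonresonant}

So far, we control $h_\theta$ on one side of the two graphs. We now show that in the non-resonant case the attractor winds around the whole fibre on arbitrarily short intervals. Otherwise, it could be lifted to the real line, and this would force a resonance.

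\begin{lemma}\label{l.winding}
If $(\alpha,A)$ is non-resonant, then $\PP$ is a limit set of $u$ of order $H:=\tau+4$.
\end{lemma}

\begin{proof}
Assume that this is false. All implicit constants below are independent of the small number $r$ and of the intervals considered. We call a set \emph{negligible} if it has measure $O(r^H)$, and start with two observations.

First, there is $\eta>0$ such that for every interval $I$ of length $r$, there is $\xi_I\in\PP$ for which $\{\theta\in I\mid d(u(\theta),\xi_I)<\eta\}$ is negligible. Otherwise, a sequence of intervals would have the limit set $\PP$.

Secondly, let $\eta'>0$ be fixed, let $I$ have length at most $r$, and suppose that on $I$ the $\eta'$-neighbourhoods of two points $\xi,\xi'$ have negligible preimages under $u$. Then so has one of the two arcs bounded by $\xi$ and $\xi'$. Otherwise, we would obtain a disconnected limit set, contradicting Proposition~\ref{p.limit}.

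Now let $r:=2/N$ and $I_i:=[(i-1)/N,(i+1)/N]$ for $i\in\Z$. We regard $\xi_i:=\xi_{I_i}$ as an element of $[0,1)$, with $\xi_{i+N}=\xi_i$. For $\theta\in I_i$, let $\tilde u_i(\theta)$ be the lift of $u(\theta)$ to $[\xi_i,\xi_i+1)$. On $I_i\cap I_{i+1}$, the difference $\tilde u_i-\tilde u_{i+1}$ lies in $\{-1,0,1\}$ and only depends on which arc between $\xi_i$ and $\xi_{i+1}$ contains $u(\theta)$. By the second observation, it is constant outside a negligible set.

Adding suitable integers to the $\tilde u_i$, we thus obtain a measurable lift $\tilde u:\R\to\R$ of $u$ with the following properties. On each $I_i$, the difference $\tilde u-\tilde u_i$ is constant outside a negligible set. Further, $\tilde u=O(N)$ on bounded sets, and
\[
\tilde u(\theta+1)\ =\ \tilde u(\theta)+d_N\qquad\text{for some }d_N\in\Z\text{ with }|d_N|\leq N\ .
\]

Consider the integer-valued function $\kappa(\theta):=F_\theta(\tilde u(\theta))-\tilde u(\theta+\alpha)$. Let $J$ be an interval of length $1/N$, choose $i,i'$ with $J\subseteq I_i$ and $J+\alpha\subseteq I_{i'}$, and fix $\theta_J\in J$. For a sufficiently small fixed $\eta'$, the $\eta'$-neighbourhoods of $\xi_i$ and $A(\theta_J)^{-1}\xi_{i'}$ have negligible preimages in $J$. For the second point, this follows from the invariance of $u$. Outside a negligible set, $\kappa(\theta)$ only depends on which arc between these two points contains $u(\theta)$. By the second observation, $\kappa$ is constant on $J$ outside a negligible set.

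Using overlapping intervals $J$, we find an integer $k_N$ such that $\kappa=k_N$ on $[0,2]$ outside a set of measure $O(N^{1-H})$. Since $\kappa(\theta+1)=\kappa(\theta)+k_A$, this implies $k_A=0$. Moreover, $\kappa=O(N)$, and therefore
\[
\rho\ =\ \int_0^1\big(F_\theta(\tilde u(\theta))-\tilde u(\theta)\big)\,d\theta\ =\ \int_0^1\kappa\,d\theta+d_N\alpha\ =\ k_N+d_N\alpha+O(N^{2-H})\ .
\]
It follows that $\|(d_{N+1}-d_N)\alpha\|=O(N^{-\tau-2})$, while $|d_{N+1}-d_N|\leq2N+1$. By the Diophantine condition, $d_N$ is eventually constant. Hence $\rho\in\Z+\alpha\Z$, so that the cocycle is resonant.
\end{proof}

\begin{proposition}\label{p.projective}
Suppose $(\alpha,A)$ is non-resonant and $h:M\to\PP$ is continuous and satisfies \eqref{e.equivariance}. Then $h$ is defined on all of $\T\times\PP$, and there is a continuous map $B:\T\to\PGL(2,\R)$ with $h_\theta=B(\theta)$ for all $\theta$.
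\end{proposition}

\begin{proof}
By Lemma~\ref{l.winding}, $\PP$ is a limit set of $u$ at some point $\theta_*$. In particular, $M_{\theta_*}=\PP$. Since $h$ is continuous, the graph of $h_{\theta_*}$ is a limit set of $(u,\psi)$. By Proposition~\ref{p.limit}, the map $h_{\theta_*}$ is $D$-algebraic on $\PP$. The set of base points with this property is closed and invariant, and hence equal to $\T$. Thus $M=\T\times\PP$, and both orientations are admissible.

We already know that $\gamma=1$. For almost every $\theta$, choose $(a,b)$ as in the proof of Theorem~\ref{t.exponent}. By Lemma~\ref{l.power}, the map $h_\theta$ is projective on both arcs between $u(\theta)$ and $s(\theta)$, and therefore also on both arcs between $a$ and $b$. Consequently, it is locally projective outside the set $\{u(\theta),s(\theta)\}\cap\{a,b\}$, which contains at most one point. As the complement of this set is connected, $h_\theta$ is projective.

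By continuity, every $h_\theta$ is either projective or constant. The set of $\theta$ for which it is constant is closed, invariant and not all of $\T$, so that it is empty. Finally, $B(\theta):=h_\theta$ is determined by its values at three points and hence depends continuously on $\theta$.
\end{proof}

\section{Analyticity of conjugacies}\label{s.analytic}

It remains to improve the regularity of $B$. To that end, we realise the Oseledets directions as boundary values of bounded holomorphic functions on a strip $\Sigma=\{0<\im z<y_1\}$.

As $\Sigma$ is conformally a disc, the classical factorisation theory applies \cite{Du}. A non-zero bounded holomorphic function on $\Sigma$ has boundary values whose logarithmic modulus is locally integrable, and it is the product of an inner and an outer function. Any two inner functions have a greatest common divisor. These objects are unique up to unimodular constants, and are therefore compatible with real translations. The \emph{Smirnov class} consists of the quotients of bounded functions by bounded outer functions, and a function in this class with bounded boundary values is bounded. We call $U$ \emph{periodic up to a phase} if $U(z+1)=\zeta U(z)$ for a constant $\zeta$ with $|\zeta|=1$.

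Let $L(y)$ be the exponent of $(\alpha,A(\cdot+iy))$. We use the following consequence of \cite[Theorems 5 and 6]{Av}. If $L(0)>0$, then for all sufficiently small $y_1>0$, the function $L(y)$ is affine on $[0,y_1]$, and $(\alpha,A(\cdot+iy_1))$ has a continuous uniformly hyperbolic splitting.

\begin{lemma}\label{l.section}
Let $(\alpha,A)$ be an analytic cocycle with $L>0$. For all small $y_1$, there is a bounded holomorphic map $U:\Sigma\to\C^2$ with $U\not\equiv0$, periodic up to a phase, such that $U(\theta)\in\C\hat u(\theta)$ for almost every real $\theta$. It can be chosen such that
\[
A(z)U(z)\ =\ \lambda_u(z)\,U(z+\alpha)
\]
with a periodic outer function $\lambda_u$. The same holds for $s$.
\end{lemma}

\begin{proof}
Let $\ell_n(y):=\int_0^1\log\|A_n(\theta+iy)\|\,d\theta$, so that $\ell_n(y)\geq nL(y)$. We claim that
\begin{equation}\label{e.rate}
\ell_n(y)\ \leq\ nL(y)+C\qquad\text{for }y\in\{0,y_1\}\text{ and all large }n\ .
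\end{equation}

Let $\delta:=|\det(\hat u,\hat s)|$ and take $X_n$ from Corollary~\ref{c.ldt} with $\eps=L/2$. Outside $X_n$, we have
\[
1\ \leq\ \|A_n\hat u\|-\|A_n\hat s\|\ \leq\ 2\delta e^{C_0n}\ .
\]
Hence, $\Leb\{\delta<e^{-C_0n}/2\}\leq e^{-cn}$, and $\log\delta$ is integrable. Expanding a unit vector in the basis $\hat u,\hat s$ shows that $\|A_n\|\leq2\|A_n\hat u\|/\delta$ outside $X_n$. On $X_n$, we use $\|A_n\|\leq e^{2C_0n}\|A_n\hat u\|$. Since $\int\log\|A_n\hat u\|\,d\theta=nL$, this proves \eqref{e.rate} for $y=0$. For $y=y_1$ the same argument applies, with $\delta$ bounded away from zero and no exceptional set.

Let $O_n$ be the outer function on $\Sigma$ with modulus $\|A_n(z-n\alpha)\|$ on both boundary lines, and let $U_n(z):=A_n(z-n\alpha)/O_n(z)$. This matrix function is periodic up to a phase and has norm at most one. The horizontal means of $\log|O_n|$ are affine in $y$. Hence, the mean of $\log\|U_n\|$ over the middle line equals
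\[
\ell_n(y_1/2)-\tfrac12\big(\ell_n(0)+\ell_n(y_1)\big)\ \geq\ -C\ ,
\]
where we use \eqref{e.rate} and the fact that $L(y)$ is affine.

Thus, a subsequence of $(U_n)$ converges locally uniformly to a non-zero limit, and the boundary values converge weak-$*$. For every unit vector $w$ and almost every real $\theta$, we have
\[
|\det(U_n(\theta)w,\hat u(\theta))|\ \leq\ \|A_n(\theta-n\alpha)^{-1}\hat u(\theta)\|\ \to\ 0\ .
\]
Hence, a non-zero column $U$ of the limit has the required boundary values. We divide it by the greatest common inner divisor of its two components, which preserves all properties obtained so far.

The bounded function $\det(A(z)U(z),U(z+\alpha))$ vanishes almost everywhere on $\R$, and hence identically. Therefore, $A(z)U(z)=\lambda_u(z)U(z+\alpha)$, where $\lambda_u$ is periodic and of the form $O\,\Theta_1/\Theta_2$, with $O$ outer and $\Theta_1,\Theta_2$ coprime inner functions. Now $\Theta_2$ divides both components of $U(\cdot+\alpha)$. Similarly, $\Theta_1$ divides both components of $AU$, and thus those of $U$. Hence, $\Theta_1$ and $\Theta_2$ are constant.
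\end{proof}

\begin{proposition}\label{p.analytic}
Let $(\alpha,A)$ and $(\alpha,A')$ be analytic cocycles with positive exponents. If $B:\T\to\PGL(2,\R)$ is continuous and satisfies $B(\theta+\alpha)A(\theta)=A'(\theta)B(\theta)$ projectively, then $B$ is real-analytic.
\end{proposition}

\begin{proof}
We pass to the double cover of $\T$, which preserves the Diophantine property, and replace $A'$ by $-A'$ if necessary. Then we may assume that $B$ is a periodic matrix function with $|\det B|=1$ and that the equation holds for matrices. In particular, $Bu=u'$ and $Bs=s'$.

Let $U,S,U',S'$ be the maps given by Lemma~\ref{l.section} for $u,s,u',s'$, on a common strip $\Sigma$. On the real line, we have $BU=bU'$ with a measurable function $b$ which is periodic up to a phase. Further, $\log|b|$ is locally integrable, and the conjugacy equation gives
\[
\frac{b(\theta+\alpha)}{b(\theta)}\ =\ \frac{\lambda_{u'}(\theta)}{\lambda_u(\theta)}\ .
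\]
Let $b_0$ be the outer function with modulus $|b|$ on the lower and modulus one on the upper boundary line. Then $\omega:=b/b_0$ is unimodular on $\R$ and periodic up to a phase. It satisfies
\[
\omega(\theta+\alpha)\ =\ E(\theta)\,\omega(\theta)\ ,\qquad\text{where}\quad E(z):=\frac{\lambda_{u'}(z)\,b_0(z)}{\lambda_u(z)\,b_0(z+\alpha)}\ .
\]
The function $E$ is periodic and outer, and has modulus one on $\R$. By reflection, it is real-analytic there.

As $\alpha$ is Diophantine, we can write $E(\theta)=\zeta e^{2\pi ik\theta}e^{i(\chi(\theta+\alpha)-\chi(\theta))}$ with $|\zeta|=1$, $k\in\Z$ and a real-analytic function $\chi:\T\to\R$. For a suitable real $t$, the function $\omega_1(\theta):=\omega(\theta)e^{-i\chi(\theta)-it\theta}$ is periodic, and
\[
\omega_1(\theta+\alpha)\ =\ \zeta'e^{2\pi ik\theta}\omega_1(\theta)\qquad\text{with }|\zeta'|=1\ .
\]
The moduli of the Fourier coefficients of $\omega_1$ are thus invariant under the shift by $k$, which forces $k=0$. Hence, $\omega_1$ is an eigenfunction of the rotation, that is, a multiple of a single exponential. It follows that $\omega$ is bounded and holomorphic near $\R$. Consequently, $BU=\omega b_0U'$ is the boundary value of a Smirnov function on a thinner strip. The same applies to $BS$.

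Next, $\Delta:=\det(U,S)$ is bounded, does not vanish identically, and satisfies $\Delta(z)=\lambda_u(z)\lambda_s(z)\Delta(z+\alpha)$. The modulus of its inner factor is therefore invariant under the translations by $1$ and by $\alpha$, so that it only depends on $\im z$. An inner function with this property has no zeros, and its logarithmic modulus is affine in $\im z$ and vanishes on both boundary lines. Thus, $\Delta$ is outer.

It follows that $B=(BU,BS)(U,S)^{-1}$ is the boundary value of a Smirnov function $\tilde B$ on a thinner strip. By uniqueness of boundary values, $\tilde B$ is periodic. After shrinking the strip once more, it has bounded values on both boundary lines and is therefore bounded. Since its values on $\R$ are real, it extends holomorphically across $\R$ by reflection. The extension agrees with $B$ almost everywhere, and by continuity everywhere.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{t.rigidity}]
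We apply the reduction from Section~\ref{s.exponent} to $\pi|_M$. By Proposition~\ref{p.projective}, we have $\pi(\theta,x)=(k\theta+c,B(\theta)x)$ on all of $\T\times\PP$, where $B$ is continuous and $B(\theta+\alpha)A(\theta)=A'(k\theta+c)B(\theta)$. By Proposition~\ref{p.analytic}, $B$ is real-analytic. A map of this form is injective only if $k=\pm1$.
\end{proof}

\section{Pinched skew products}\label{s.pinched}

We finally turn to the family \eqref{e.pinched}. Here, the invariant can be read off from the time that an orbit spends near the zero line $\T\times\{0\}$ after passing close to the pinched fibre.

\begin{proof}[\bf Proof of Proposition~\ref{p.pinched}]
Assume for a contradiction that $\pi$ conjugates $g_a$ to $g_{a'}$, where $2<a<a'$. The fibre over $0$ is mapped to a point of the zero line. Hence, this line is contained in every orbit closure and is the unique minimal set of both maps.

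The difference between the base coordinates of $\pi(\theta,x)$ and $(\theta,x)$ is a continuous invariant function, and thus constant. The constant is zero, since both maps fail to be injective precisely on the fibre over $0$. Therefore, $\pi$ maps each fibre to itself and fixes the points $(\theta,0)$ and $(\theta,1)$.

For small $t>0$, let $x_n$ and $x_n'$ be the fibre coordinates of $g_a^n(t,1)$ and $g_{a'}^n(t,1)$. Both $x_1$ and $x_1'$ are comparable to $t$. Equidistribution, together with the control of the singularity provided by Lemma~\ref{l.sum}, gives $\sum_{j=1}^n\log|2\sin\pi j\alpha|=o(n)$. Since $\|j\alpha\|\geq cj^{-\tau}$, this implies for every fixed $\beta>0$ that
\[
\prod_{j=1}^{n-1}|\sin\pi(t+j\alpha)|\ =\ 2^{-n}\,t^{o(1)}\qquad\text{as }t\to0\ ,
\]
uniformly in $1\leq n\leq\beta\log(1/t)$.

Choose $\eta>0$ with $b:=\tanh(a'\eta)/\eta>a$, and then $\beta$ with
\[
1/\log(b/2)\ <\ \beta\ <\ 1/\log(a/2)\ .
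\]
Let $N:=\lfloor\beta\log(1/t)\rfloor$. As $\tanh(ax)\leq ax$, we have $x_n\leq(a/2)^nt^{1+o(1)}$ for $1\leq n\leq N$, and this tends to zero uniformly in $n$. By uniform continuity of $\pi$, it follows that $x_n'\leq\eta$ for $1\leq n\leq N$ if $t$ is small. On $[0,\eta]$ we have $\tanh(a'x)\geq bx$, so that
\[
x_N'\ \geq\ (b/2)^N\,t^{1+o(1)}\ \to\ \infty\qquad\text{as }t\to0\ .
\]
This is the required contradiction.
\end{proof}

\end{document}
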